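\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\F{\mathbb F}
\newcommand\E{\mathbb E}
\newcommand\cH{\mathcal H}
\newcommand\cT{\mathcal T}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The Tate Conjecture for Top-Degree Milnor $K$-Theory over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a function field of transcendence degree $d$ over a finite field, every $\ell$-adic Tate class of degree $d$ and twist $d$ is a linear combination of Milnor symbols. This is the top-degree case, at the generic point, of a conjecture of Beilinson and Jannsen; for $d=1$ it comes down to the finiteness of the class group. The main step is a discrete converse to Abel's theorem for linear sections of a variety over $\overline{\mathbb F}_p$.
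\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a finitely generated field of characteristic $p>0$ and transcendence degree $d\geq 1$, and let $\ell\neq p$ be a prime. The Milnor $K$-group $K_n^M(K)$ is generated by symbols $\{f_1,\dots,f_n\}$ with $f_i\in K^\times$. These are multiplicative in each entry, and vanish when two entries sum to $1$. Put
$$\cH^n(K):=\varinjlim_U H^n(U,\Q_\ell(n)),$$
where $U$ runs over the smooth affine $\F_p$-varieties with function field $K$. Cup products of Kummer classes define the symbol map
$$c_n: K_n^M(K)\otimes\Q_\ell\longrightarrow \cH^n(K).$$

Let $\F_q$ be the field of constants of $K$, and write $\overline U=U\otimes_{\F_q}\overline{\F}_p$. The weights of $H^{n-1}(\overline U,\Q_\ell(n))$ are negative, so the Hochschild--Serre spectral sequence identifies $H^n(U,\Q_\ell(n))$ with the Frobenius invariants in $H^n(\overline U,\Q_\ell(n))$. Thus the following is a form of the Tate conjecture.

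\begin{conj}[Beilinson, Jannsen]\label{conj}
The map $c_n$ is surjective.
\end{conj}

Beilinson proposed the Hodge-theoretic version in \cite{Be}; see \cite{dJL} for its formulation at the generic point. The $\ell$-adic version over finite fields is part of Jannsen's conjectures \cite[\S 12]{Ja}. Since $\cH^n(K)=0$ for $n>d$, the highest degree in which it has content is $n=d$. This case is closely tied to Parshin's conjecture for zero-cycles \cite{Ge}, and it is the subject of this paper. For curves it is classical.

\begin{prop}\label{curves}
If $d=1$, then $c_1$ is surjective.
\end{prop}

\begin{rem}
If $d=2$ and $X$ is a smooth projective model of $K$, the cokernel of $c_2$ is $CH^2(X,1)\otimes\Q_\ell$. So the work of Soul\'e and Kahn \cite{So,Ka} gives the conjecture for special surfaces, such as products of curves. We know of no published proof that $c_d$ is surjective for even one field with $d\geq 3$. There are no easy cases: by taking norms and residues, the statement for one field of transcendence degree $d$ implies it for every field of transcendence degree $d-1$. In characteristic zero, analogues are known for particular open varieties \cite{AS,AK}.
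\end{rem}

\begin{rem}
The norm residue theorem \cite{Vo} expresses an integral class modulo $\ell^m$ as a sum of symbols, but on an open set which shrinks as $m$ grows. This does not give Conjecture \ref{conj}. More generally, methods with finite coefficients leave uniquely divisible groups undetermined; see \cite{KS,GKR} for results obtained in this way.
\end{rem}

It is worth recalling why the conjecture holds for curves, since the reason is special to dimension one.

\begin{proof}[Proof of Proposition \ref{curves}]
Let $X$ be the smooth projective model of $K$. An invariant class in $H^1(\overline U,\Q_\ell(1))$ is determined by its residues, because $H^1(\overline X,\Q_\ell(1))$ has weight $-1$. The residues form a $\Q_\ell$-divisor of degree zero on $X$. As $\operatorname{Pic}^0(X)$ is finite, this divisor is a linear combination of principal divisors.
\end{proof}

\begin{exam}\label{surface}
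Let $X\subset\mathbb P^N$ be a smooth surface, and let $D=\{x=0\}$ and $D'=\{y=0\}$ be smooth hyperplane sections which meet transversally. Choose two rational points $P,P'\in D\cap D'$. There is a Tate class on $X\setminus(D\cup D')$ with double residue $1$ at $P$, $-1$ at $P'$, and $0$ at the other intersection points. The obvious symbol $\{x/h,y/h\}$, with $h$ a general linear form, has the same residue at every point of $D\cap D'$. The obstruction to finding better symbols lies in $CH^2(X,1)$, which is not given as the group of points of an algebraic group. So the preceding proof has no evident analogue.
\end{exam}

We will separate the points in Example \ref{surface} by using all hyperplanes defined over a large finite field at once. Each linear section whose points are rational gives a linear relation between local contributions at those points. Equidistribution shows that the contributions of different points are almost orthogonal, and it follows that there are enough relations to isolate each of them. In general dimension, the outcome is that the residue theorem on curves is the only constraint on the residues of symbols.

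\begin{thm}\label{residuethm}
Let $X$ be a smooth projective variety of dimension $d\geq1$ over $k=\overline{\F}_p$, and let $Y\subset X$ be a simple normal crossings divisor. Then every rational cycle of top dimension on the dual complex of $Y$ is the system of residues of an element of $K_d^M(k(X))\otimes\Q$.
\end{thm}

Definition \ref{cycledef} gives the precise meaning of this statement. Combining it with de Jong's alterations, we obtain our main result.

\begin{thm}\label{main}
Let $K$ be a finitely generated field of characteristic $p>0$ and transcendence degree $d\geq 1$, and let $\ell\neq p$. Then
$$c_d:K_d^M(K)\otimes\Q_\ell\longrightarrow\cH^d(K)$$
is surjective.
\end{thm}

\begin{rem}
The theorem computes $K_d^M(K)\otimes\Q_\ell$ modulo the divisible elements of $K_d^M(K)$ (Corollary \ref{structure}). It also shows that, modulo such elements, Kato's complex of Milnor $K$-groups on a smooth projective variety is rationally exact in positive degrees, as Parshin's conjecture predicts (Corollary \ref{gersten}).
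\end{rem}

\begin{rem}
Our key proposition is a discrete relative of the converse of Abel's theorem \cite{Gr}. Deducing an exact vanishing statement from an $L^2$ estimate on a finite configuration is in the spirit of Garland's method \cite{Ga}. We also use Harris's method of computing monodromy groups \cite{Ha}, and the combination of Cauchy--Schwarz with the Lang--Weil bounds familiar from Tao's algebraic regularity lemma \cite{Ta}.
\end{rem}

\section{Residues}\label{residues}

This section collects the facts about iterated residues that reduce Theorem \ref{main} to Theorem \ref{residuethm}. Throughout, $k=\overline{\F}_p$, varieties are irreducible, and $E$ is a function field of transcendence degree $d$ over $k$.

\begin{defn}
A \emph{Parshin valuation} of $E$ is a surjective valuation $v:E^\times\to\Z^d$, where $\Z^d$ is ordered lexicographically. Its \emph{residue} is the homomorphism $\Res_v:K_d^M(E)\to\Z$ given by
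$$\Res_v\{f_1,\dots,f_d\}=\det\big(v(f_1),\dots,v(f_d)\big).$$
\end{defn}

This is well defined, since $f+g=1$ forces $v(f)=0$, $v(g)=0$ or $v(f)=v(g)$. By Abhyankar's inequality the residue field of $v$ is $k$. Hence the center of $v$ on any projective model is a closed point.

Let $E_v$ be the henselization of $E$ at $v$. Its absolute Galois group is an extension of $\prod_{\ell'\neq p}\Z_{\ell'}(1)^d$ by a pro-$p$ group. So cup product and $v$ give isomorphisms
$$H^d(E_v,\mu_{\ell^m}^{\otimes d})\simeq{\textstyle\bigwedge^d}(E_v^\times/\ell^m)\simeq\Z/\ell^m.$$
Passing to the limit, we obtain $\Res_v:H^d(U,\Q_\ell(d))\to\Q_\ell$ for every smooth model $U$ of $E$. It agrees with the previous map on symbols.

A class in $H^d(U,\Q_\ell(d))$ is a \emph{Tate class} if some power of Frobenius fixes it, for some descent of $U$ to a finite field. Let $\cT(E)$ be the direct limit over $U$ of the spaces of Tate classes. It contains the classes of symbols. For a finite extension $E'/E$, the usual trace argument shows that $\cT(E)\to\cT(E')$ is injective. A Parshin valuation $w$ of $E'$ restricts, after normalization, to a Parshin valuation $v$ of $E$, and on classes from $E$ the map $\Res_w$ is an integer multiple of $\Res_v$.

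Now let $X$ be a smooth projective model of $E$, and let $Y=Y_1\cup\dots\cup Y_r$ be a simple normal crossings divisor. A \emph{node} is a point lying on $d$ of the components.

\begin{defn}\label{cycledef}
A \emph{cycle} $z$ on $Y$ assigns a number $z_P(a_1,\dots,a_d)$ to each node $P$ and each ordering $Y_{a_1},\dots,Y_{a_d}$ of the components through $P$. We require that $z_P$ be alternating, and that for distinct $a_1,\dots,a_{d-1}$ and each component $\Gamma$ of the curve $Y_{a_1}\cap\dots\cap Y_{a_{d-1}}$,
\begin{equation}\label{cycle}
\sum_{b\notin\{a_1,\dots,a_{d-1}\}}\ \sum_{P\in\Gamma\cap Y_b}z_P(a_1,\dots,a_{d-1},b)=0.
\end{equation}
If $d=1$ we take $\Gamma=X$. For a Parshin valuation $v$ centered at a node $P$, put
$$z(v)=z_P(a_1,\dots,a_d)\det\big(v(f_1),\dots,v(f_d)\big),$$
where $f_i$ is a local equation for $Y_{a_i}$ at $P$. For all other $v$, put $z(v)=0$. We say that $z$ is the \emph{system of residues} of a class $\alpha$ if $\Res_v\alpha=z(v)$ for every Parshin valuation $v$ of $E$.
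\end{defn}

\begin{lem}\label{edge}
Every $\alpha\in H^d(X\setminus Y,\Q_\ell(d))$ has a $\Q_\ell$-valued cycle on $Y$ as its system of residues. If $\alpha$ is a Tate class and all its residues vanish, then $\alpha=0$.
\end{lem}

\begin{proof}
Let $j:X\setminus Y\to X$ be the inclusion. The stalk of $R^bj_*\Q_\ell(b)$ at a point is the $b$th exterior power of the space spanned by the local equations of the components through that point. Thus $R^dj_*\Q_\ell(d)$ is supported on the nodes, and the germ of $\alpha$ at a node $P$ has the form $z_P(a_1,\dots,a_d)\{f_1,\dots,f_d\}$. If $v$ has center $P$, then $\Spec E_v\to X$ factors through the henselization of $X$ at $P$. This gives $\Res_v\alpha=z(v)$ for all $v$.

Taking successive residues along $Y_{a_1},\dots,Y_{a_{d-1}}$ produces a class of degree one on an open subset of $\Gamma$. Up to a common sign, its residues are the terms of \eqref{cycle}. So they sum to zero.

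Let $Y^{(b)}$ be the disjoint union of the $b$-fold intersections of components, with $Y^{(0)}=X$. In the Leray spectral sequence
$$H^a\big(Y^{(b)},\Q_\ell(d-b)\big)\Longrightarrow H^{a+b}\big(X\setminus Y,\Q_\ell(d)\big),$$
the term with $a+b=d$ is pure of weight $-a$ \cite{De}. Hence the kernel of $\alpha\mapsto(z_P)$ has negative weights, and contains no nonzero Tate class. Finally, each $z_P$ is itself a residue, since there is a Parshin valuation centered at $P$ which sends $f_1,\dots,f_d$ to the standard basis.
\end{proof}

We use de Jong's theorem \cite[Theorem 4.1]{dJ} in the following form. For every quasi-projective $k$-variety $U$, there are a smooth projective variety $X$, a simple normal crossings divisor $Y\subset X$, and a proper, surjective, generically finite map $X\setminus Y\to U$.

\begin{cor}\label{detect}
An element of $\cT(E)$ all of whose residues vanish is zero.
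\end{cor}

\begin{proof}
Represent it on a model $U$, and pull it back to an alteration $X\setminus Y$. The residues of the pullback vanish, so the pullback is zero by Lemma \ref{edge}. Now use the injectivity of $\cT(E)\to\cT(k(X))$.
\end{proof}

\section{Sums over Linear Sections}\label{sums}

Fix $X$ and $Y=Y_1\cup\dots\cup Y_r$ as above. We call a list of divisors \emph{transverse} if, for every $j$, the scheme-theoretic intersection of any $j$ of them is empty or smooth of codimension $j$.

Let $L$ be a power of a very ample line bundle, so large that every $L(-Y_a)$ is very ample and that
\begin{equation}\label{six}
V:=H^0(X,L)\to H^0(T,L|_T)\ \text{ is onto whenever $T\subset X$ has length at most $6$.}
\end{equation}
By Bertini's theorem we can choose $y_a\in V$ with $\dv(y_a)=Y_a+Y_a'$ so that the list $Y_1,Y_1',\dots,Y_r,Y_r'$ is transverse. For a finite set $\Sigma\subset X(k)$, let $V_\Sigma\subset V$ be the subspace of sections vanishing on $\Sigma$.

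\begin{defn}
A \emph{letter} is an element of the disjoint union $\{1,\dots,r\}\sqcup V$. An index $a$ has the section $y_a$ and the two divisors $Y_a,Y_a'$ attached to it. A nonzero $s\in V$ has the section $s$ and the divisor $\dv(s)$. A tuple of nonzero letters is \emph{transverse} if the list of all its divisors is transverse. A \emph{zero} of the tuple is a common zero of its sections. The zero is \emph{simple} if it lies on only one of $Y_a,Y_a'$ for each index $a$ in the tuple.
\end{defn}

Transversality is an open condition on the entries in $V$. Every zero of a transverse $d$-tuple is simple, and the $d$ sections give a regular system of parameters there. We write $x^i$ for the tuple $x$ with its $i$th entry deleted, and $x[i\to t]$ for $x$ with its $i$th entry replaced by $t$.

\begin{lem}\label{bertini}
Let $x$ be a transverse tuple of length less than $d$, and let $\Sigma$ be a set of at most two simple zeros of $x$. Then $(x,t)$ is transverse for general $t\in V_\Sigma$.
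\end{lem}

\begin{proof}
By \eqref{six}, the system $V_\Sigma$ has no base points and separates tangent vectors on $X\setminus\Sigma$. So Bertini's theorem applies there. A point $P\in\Sigma$ lies on fewer than $d$ of the divisors of $x$, so their intersection has positive dimension at $P$. By \eqref{six} again, a general $t\in V_\Sigma$ has nonzero derivative along this intersection at $P$.
\end{proof}

Call $t\in V$ \emph{admissible} for a transverse $d$-tuple $x$ if every $x[i\to t]$ is transverse. By the lemma, a general $t\in V$ is admissible. So is a general $t\in V_P$, for any zero $P$ of $x$.

For the rest of this section, fix $1\leq e\leq d$ and an increasing tuple $J$ of $d-e$ indices. The zero locus $Z$ of $J$ is a union of smooth irreducible components $Z_c$ of dimension $e$, and each simple zero lies on exactly one of them. Put $m_c=(L^e\cdot Z_c)$. For $s\in V^j$, the words ``transverse'', ``zero'', ``simple'' and ``admissible'' will refer to the tuple $(J,s)$. Let
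$$\Omega=\{(P,s): s\in V^e\text{ is transverse and $P$ is a zero of $s$}\}.$$
For an alternating function $\theta:V^{e-1}\to\R$, put $\delta\theta(s)=\sum_i(-1)^{i-1}\theta(s^i)$. The identity $\delta^2=0$ reads
$$\delta\theta(s)=\sum_i\delta\theta(s[i\to t]).$$
Here and below, ``alternating'' refers only to permutations of the entries. Our functions are not assumed to be linear or algebraic.

\begin{prop}\label{key}
Let $f:\Omega\to\R$ be alternating in $s$, and put $F(s)=\sum_Pf(P,s)$. Suppose that for every transverse $s\in V^e$ and every admissible $t$,
\begin{enumerate}
\item[(a)] $f(P,s)=\sum_if(P,s[i\to t])$ for each zero $P$ of $s$ with $t(P)=0$;
\item[(b)] $F(s)=\sum_iF(s[i\to t])$.
\end{enumerate}
Then there are alternating functions $\theta_c:V^{e-1}\to\R$ such that $f(P,s)=\delta\theta_c(s)$ whenever $P\in Z_c$.
\end{prop}

For $e=1$ this says that a function on a curve whose sums over transverse hyperplane sections are all equal is constant on each component. The proof rests on three lemmas.

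\begin{lem}\label{monodromy}
Let $C_1,\dots,C_h\subset X$ be distinct smooth irreducible closed curves, and let $\Sigma\subset X(k)$ have at most two elements. Put $n_i=(L\cdot C_i)-|\Sigma\cap C_i|$. A general $t\in V_\Sigma$ has $n_i$ distinct zeros on $C_i\setminus\Sigma$, and the monodromy group of these zeros is $\prod_i\mathfrak S_{n_i}$.
\end{lem}

\begin{proof}
Let $T$ be the union of $\Sigma$ and the pairwise intersections of the curves, and put $C_i^\circ=C_i\setminus T$. By \eqref{six}, a general $t\in V_\Sigma$ does not vanish on $T\setminus\Sigma$, and its restriction to $C_i$ has order one at each point of $\Sigma\cap C_i$. A multiple zero at a given point of $C_i^\circ$ imposes two conditions, so a general $t$ has none. This proves the first assertion.

The variety $I_i=\{(t,R)\in V_\Sigma\times C_i^\circ:t(R)=0\}$ is a vector bundle over $C_i^\circ$. Likewise, the variety of sections with an ordered pair of distinct zeros on $C_i^\circ$ is a vector bundle over an irreducible base. Hence the monodromy group is doubly transitive on the zeros lying on $C_i^\circ$.

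Fix $R\in C_i^\circ$, and let $t_0$ be general among the elements of $V_\Sigma$ whose restriction to $C_i$ vanishes twice at $R$. The same count, now with subschemes of length up to $6$, shows that this zero has order exactly two, that $t_0$ has no other multiple zero on any of the curves, and that it does not vanish on $T\setminus\Sigma$. Thus all the maps $I_j\to V_\Sigma$ are finite and flat near $t_0$. Over the henselization at $t_0$ they split into pieces of degree one, together with a single piece of degree two. That piece is local and regular, hence irreducible, and it is generically \'etale. So the monodromy group contains a transposition of two zeros on $C_i$ which fixes all the other zeros on all the curves. By double transitivity it contains every such transposition.
\end{proof}

Choose a finite field over which $X$, $L$, the $y_a$, the $Y_a$ and the $Z_c$ are defined, and let $\F_Q$ be a finite extension of it. Until the end of the proof of Lemma \ref{estimates}, points and sections are $\F_Q$-rational unless stated otherwise. The symbol $\E$ denotes an average.

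We use the Lang--Weil bounds \cite{LW} in the following uniform form. In a fixed family of finite type, an $n$-dimensional fiber over an $\F_Q$-point has $O(Q^n)$ rational points, and it has $Q^n+O(Q^{n-1/2})$ if it is geometrically irreducible. All varieties below lie in finitely many such families. So the implied constants depend only on $X$, $Y$, $L$ and the $y_a$. In particular, a nonempty open condition on a space of sections fails with probability $O(Q^{-1})$.

Call $s\in V^e$ \emph{split} if it is transverse and all its geometric zeros are rational. Let $\sigma$ be the indicator function of the split tuples. If $\Sigma$ is a set of one or two simple zeros of $J$, put
$$\mu_\Sigma=\prod_c\frac1{(m_c-|\Sigma\cap Z_c|)!}.$$

\begin{lem}\label{equi}
Let $\Sigma$ be as above.
\begin{enumerate}
\item If $s'\in V_\Sigma^{e-1}$ is transverse, then $\E_{t\in V_\Sigma}\,\sigma(s',t)=\mu_\Sigma+O(Q^{-1/2})$.
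\item If $e\geq2$ and $s''\in V_\Sigma^{e-2}$ is transverse, then for all $a,b:V_\Sigma\to\R$,
$$\E_{t,t'\in V_\Sigma}\big(\sigma(s'',t,t')-\mu_\Sigma\big)a(t)b(t')=O(Q^{-1/4})(\E a^2)^{1/2}(\E b^2)^{1/2}.$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) The curves cut on the $Z_c$ by $s'$ are smooth and distinct. They are geometrically connected because $L$ is ample. By Lemma \ref{monodromy}, the variety of general $t\in V_\Sigma$, together with an ordering of the remaining zeros on each curve, is geometrically irreducible. Its rational points lie over the $t$ all of whose zeros are rational, with $\mu_\Sigma^{-1}$ points over each. Now apply Lang--Weil and Lemma \ref{bertini}.

(2) Put
$$\kappa(t_1,t_2)=\E_{t'\in V_\Sigma}\big(\sigma(s'',t_1,t')-\mu_\Sigma\big)\big(\sigma(s'',t_2,t')-\mu_\Sigma\big).$$
For all but a proportion $O(Q^{-1})$ of pairs, the tuples $(s'',t_1)$ and $(s'',t_2)$ are transverse and their zero curves have no common component. Applying the argument of (1) to the components of both curves together gives
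$$\E_{t'}\,\sigma(s'',t_1,t')\sigma(s'',t_2,t')=\mu_\Sigma^2+O(Q^{-1/2}).$$
So $\kappa=O(Q^{-1/2})$ for these pairs. As $|\kappa|\leq1$ always, $\E\kappa^2=O(Q^{-1})$. If $A$ is the operator with kernel $\sigma-\mu_\Sigma$, then $AA^*$ has kernel $\kappa$. Hence $\|A\|^2\leq(\E\kappa^2)^{1/2}=O(Q^{-1/2})$.
\end{proof}

Let $B$ be the set of pairs $(P,s)$ with $P$ a simple zero of $J$ and $s\in V_P^e$. For real functions $u,u'$ on $B$, define
\begin{align*}
\langle u,u'\rangle&=\E_{s\in V^e}\sum_Pu(P,s)u'(P,s),\\
S_1(u,u')&=\E_{s\in V^e}\,\sigma(s)\sum_Pu(P,s)u'(P,s),\\
S_2(u,u')&=\E_{s\in V^e}\,\sigma(s)\sum_{P\neq P'}u(P,s)u'(P',s),
\end{align*}
where the sums are over points with $(P,s),(P',s)\in B$. Write $\|u\|^2=\langle u,u\rangle$. A split tuple has $\sum m_c$ zeros, so both $S_1$ and $S_2$ are $O(\|u\|\|u'\|)$.

Call $u$ an \emph{$i$-function} if it does not depend on $s_i$ and vanishes unless $s^i$ is transverse. For such $u$ put
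$$\overline u_c(s^i)=Q^{-1}\sum_{P\in Z_c}u(P,s^i),$$
summing over the simple zeros of $s^i$ on $Z_c$. A transverse $s^i$ has $O(Q)$ zeros, and $\|u\|^2=\E_{s^i}\,Q^{-1}\sum_Pu^2$. So Cauchy--Schwarz gives
$$\|\overline u_c\|:=(\E\,\overline u_c^2)^{1/2}=O(\|u\|).$$
Finally, let $\mu$ be the function $(P,s)\mapsto\mu_{\{P\}}$. It depends only on the component containing $P$, and it is at least $1/\prod m_c!$.

\begin{lem}\label{estimates}
Let $u$ be an $i$-function and $u'$ a $j$-function. Then
\begin{enumerate}
\item $S_1(u,u')=\langle\mu u,u'\rangle+O(Q^{-1/4})\|u\|\|u'\|$;
\item $S_2(u,u')=O\big(Q^{-1/4}\|u\|+\max_c\|\overline u_c\|\big)\|u'\|$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix $P$ and the entries of $s$ other than $s_i,s_j$. We may assume these entries are transverse, since otherwise $u$ vanishes. Average over the remaining entries using Lemma \ref{equi} with $\Sigma=\{P\}$, applying its first part if $i=j$ and its second part if $i\neq j$. Then sum the errors by Cauchy--Schwarz.

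(2) Write $\mu_{cc'}$ for the value of $\mu_{\{P,P'\}}$ when $P\in Z_c$ and $P'\in Z_{c'}$ are distinct. If $i=j$, Lemma \ref{equi}(1) gives
$$S_2(u,u')=\E_{s^i}\,Q^{-2}\sum_{P\neq P'}\big(\mu_{\{P,P'\}}+O(Q^{-1/2})\big)u(P,s^i)u'(P',s^i).$$
There are $O(Q)$ points in the sum, so the error terms contribute $O(Q^{-1/2})\|u\|\|u'\|$. Adding the terms with $P=P'$ costs $O(Q^{-1})\|u\|\|u'\|$. What remains is $\sum_{c,c'}\mu_{cc'}\E\,\overline u_c\overline{u'}_{c'}$, which satisfies the required bound.

Suppose $i\neq j$. Fix the tuple $s''$ of the other $e-2$ entries, which we may assume is transverse. In what follows, $P$ and $P'$ run over its $O(Q^2)$ simple zeros. Write $u=u(P,t)$ with $t=s_j$, and $u'=u'(P',t')$ with $t'=s_i$. Put
$$|u|^2=Q^{-2}\sum_P\E_{t\in V_P}\,u(P,t)^2,$$
so that $\|u\|^2=\E_{s''}|u|^2$, and similarly for $u'$. The contribution of $s''$ to $S_2$ is
\begin{equation}\label{fiber}
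Q^{-4}\sum_{P\neq P'}\E_{t,t'\in V_{\{P,P'\}}}\,\sigma(s'',t,t')\,u(P,t)u'(P',t').
\end{equation}
If $u(P,t)\neq0$, then $(s'',t)$ is transverse, so $t$ vanishes at only $O(Q)$ of the points $P'$. Therefore
$$Q^{-4}\sum_{P\neq P'}\E_{t\in V_{\{P,P'\}}}\,u(P,t)^2=O(|u|^2),$$
and likewise for $u'$. By Lemma \ref{equi}(2) and Cauchy--Schwarz, \eqref{fiber} equals
$$Q^{-4}\sum_{P\neq P'}\mu_{\{P,P'\}}\,a(P,P')a'(P',P)+O(Q^{-1/4})|u||u'|,$$
where $a(P,P')$ is the average of $u(P,\cdot)$ over $V_{\{P,P'\}}$, and $a'$ is defined in the same way from $u'$.

Let $a(P)$ be the average of $u(P,\cdot)$ over $V_P$. On $V_P$ consider the functions $\chi_{P'}(t)=Q\cdot 1_{t(P')=0}-1$ for $P'\neq P$. They have mean square $Q-1$. They are orthogonal, because any three points impose independent conditions on $V$. Since $a(P,P')-a(P)=\E\,u(P,\cdot)\chi_{P'}$, Bessel's inequality gives
$$Q^{-4}\sum_{P\neq P'}\big(a(P,P')-a(P)\big)^2\leq Q^{-1}|u|^2.$$
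So we may replace $a(P,P')$ by $a(P)$ and $a'(P',P)$ by $a'(P')$, and then add the diagonal terms, at a total cost of $O(Q^{-1/2})|u||u'|$. Finally,
$$Q^{-2}\sum_{P\in Z_c}a(P)=\E_{t\in V}\,\overline u_c.$$
Thus \eqref{fiber} is $\sum_{c,c'}\mu_{cc'}(\E_t\overline u_c)(\E_{t'}\overline{u'}_{c'})+O(Q^{-1/4})|u||u'|$. Averaging over $s''$ proves (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
The conditions $f(P,s)=\delta\theta_c(s)$ are linear equations in the values of the $\theta_c$, each with finitely many unknowns. Such a system is solvable if all its finite subsystems are. So it suffices to solve the equations in which $(P,s)$ is $\F_Q$-rational, for every sufficiently large $Q$.

We first normalize $f$. Choose $t\in V$, defined over $k$, which is admissible for all the transverse $\F_Q$-rational $e$-tuples. By (b), on these tuples $F=\delta\Theta$, where $\Theta(s')=F(t,s')$ if $(t,s')$ is transverse and $\Theta(s')=0$ otherwise. From now on all points and sections are $\F_Q$-rational.

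Consider the Euclidean space of functions on the finite set of split tuples, and its subspace $W$ of functions $\delta\theta$. Put $F_c(s)=\sum_{P\in Z_c}f(P,s)$, and choose $\theta_c$ so that $m_c\delta\theta_c$ is the orthogonal projection of $F_c$ to $W$. Replace $f(P,s)$ by $f(P,s)-\delta\theta_c(s)$ for $P\in Z_c$. The new function is alternating and satisfies (a). The new $F_c$ are orthogonal to $W$. Since their sum lies in $W$, it is zero, and so
\begin{equation}\label{zero}
S_1(f,f)+S_2(f,f)=\E_s\,\sigma(s)\Big(\sum_Pf(P,s)\Big)^2=0.
\end{equation}
Here we have extended $f$ by zero from $\Omega$ to $B$. Moreover, the antisymmetrization of any function $h(s^i)$ lies in $W$, and $F_c$ is alternating. Hence
\begin{equation}\label{orth}
\E_s\,\sigma(s)F_c(s)h(s^i)=0\quad\text{for all $c$, $i$ and $h$}.
\end{equation}

We claim that $f=0$ if $Q$ is large. If not, scale so that $\|f\|=1$. Below, $o(1)$ denotes a quantity which tends to zero as $Q\to\infty$, uniformly in $f$. Put
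$$g_i(P,s)=\E_{t\in V_P}\,f(P,s[i\to t]),\qquad g=g_1+\dots+g_e.$$
Then $g_i$ is an $i$-function and $\|g_i\|\leq1$. For $(P,s)\in\Omega$, the identity (a) holds for all but a proportion $O(Q^{-1})$ of the $t\in V_P$. Cauchy--Schwarz gives
$$(f-g)(P,s)^2=O(Q^{-1})\Big(f(P,s)^2+\sum_i\E_{t\in V_P}\,f(P,s[i\to t])^2\Big).$$
Outside $\Omega$ we have $f=0$. If $g_i(P,s)\neq0$, then $s^i$ is transverse, so by Lemma \ref{bertini} all but a proportion $O(Q^{-1})$ of the choices of $s_i\in V_P$ give a point of $\Omega$. Thus the part of $g_i$ outside $\Omega$ has norm $O(Q^{-1/2})$. Altogether,
$$\|f-g\|=O(Q^{-1/2}).$$

Fix $i$ and $c$, and write $h=\overline{(g_i)}_c$. Let $u(P,s)=h(s^i)$ for $P\in Z_c$, and $u(P,s)=0$ otherwise. This is an $i$-function with $\|u\|=O(1)$, and
$$\langle f,u\rangle=\langle g_i,u\rangle=\|h\|^2.$$
By \eqref{orth} and Lemma \ref{estimates}(1),
$$0=S_1(f,u)=S_1(g,u)+o(1)=\langle\mu f,u\rangle+o(1).$$
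Since $\mu$ is a positive constant on the support of $u$, we get $\|h\|=o(1)$.

Lemma \ref{estimates}(2) now gives $S_2(g_i,g_j)=o(1)$ for all $i,j$. Hence $S_2(f,f)=o(1)$. On the other hand, Lemma \ref{estimates}(1) gives
$$S_1(f,f)=\langle\mu g,g\rangle+o(1)\geq\frac1{\prod m_c!}+o(1).$$
For large $Q$ this contradicts \eqref{zero}.
\end{proof}

\section{Symbols with Prescribed Residues}

We keep $X$, $Y$, $L$ and the letters of Section \ref{sums}. The tuple $J$ is no longer fixed. We will apply Proposition \ref{key} to the zero loci of all tuples of indices, in order of decreasing dimension.

\begin{defn}
A \emph{cocycle} is a family of real numbers $\psi_P(x)$, indexed by the transverse $d$-tuples $x$ of letters and their zeros $P$, which is alternating in $x$ and satisfies the following for every admissible $t$:
\begin{enumerate}
\item[(A)] $\psi_P(x)=\sum_i\psi_P(x[i\to t])$ if $t(P)=0$;
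\item[(B)] $\Psi(x)=\sum_i\Psi(x[i\to t])$, where $\Psi(x)=\sum_P\psi_P(x)$.
\end{enumerate}
For a real cycle $z$ on $Y$, put $\langle\psi,z\rangle=\sum_Pz_P(a)\psi_P(a)$. Here $P$ runs over the nodes of $Y$, and $a$ is any ordering of the indices of the components through $P$.
\end{defn}

\begin{prop}\label{pairing}
For every cocycle $\psi$ and every real cycle $z$ on $Y$, we have $\langle\psi,z\rangle=0$.
\end{prop}

\begin{proof}
We first construct some cocycles for which this is clear. A \emph{stratum of type $J$}, for an increasing tuple $J$ of indices, is an irreducible component of the zero locus of $J$. Suppose we are given an alternating function $\theta_T:V^{\dim T-1}\to\R$ for each stratum $T$ of positive dimension. For a transverse $(d-1)$-tuple $(J,s)$ with a simple zero $P$, put $\theta_P(J,s)=\theta_T(s)$, where $T$ is the stratum of type $J$ through $P$. Extend $\theta_P$ to other orderings of the letters by alternation, and put
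$$\psi^\theta_P(x)=\sum_i(-1)^{i-1}\theta_P(x^i).$$

Condition (A) holds for $\psi^\theta$ because $\delta^2=0$. If $x$ is a transverse $d$-tuple and $x^i=(J,s)$, then $x$ has exactly $(L^{\dim T}\cdot T)$ zeros on each stratum $T$ of type $J$. Thus
$$\sum_P\theta_P(x^i)=\sum_T(L^{\dim T}\cdot T)\,\theta_T(s)$$
depends only on $x^i$. So (B) also follows from $\delta^2=0$. Grouping the terms of $\langle\psi^\theta,z\rangle$ according to the one-dimensional strata $\Gamma$ gives
$$\langle\psi^\theta,z\rangle=(-1)^{d-1}\sum_\Gamma\theta_\Gamma\sum_{b\notin J}\sum_{P\in\Gamma\cap Y_b}z_P(J,b).$$
Here $\Gamma$ runs over the components of the $(d-1)$-fold intersections of the $Y_a$, and $J$ is the type of $\Gamma$. This vanishes by \eqref{cycle}.

It remains to reduce $\psi$ to zero by subtracting cocycles $\psi^\theta$. Let $0\leq j<d$, and suppose that $\psi$ vanishes on all tuples containing fewer than $j$ indices. For an increasing tuple $J$ of length $j$, put $f(P,s)=\psi_P(J,s)$. In (A) and (B), the terms in which $t$ replaces an index vanish. So $f$ satisfies the hypotheses of Proposition \ref{key}, with $e=d-j$. We obtain functions $\theta_T$, for all strata $T$ of dimension $d-j$, with
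$$\psi_P(J,s)=(-1)^j\delta\theta_T(s)\quad\text{for $P\in T$}.$$
Put $\theta_T=0$ for the other strata. Then $\psi-\psi^\theta$ vanishes on all tuples containing at most $j$ indices.

After $d$ steps, $\psi$ vanishes on every tuple with at least one entry in $V$. Applying (A) with a general $t\in V_P$ shows that it vanishes on the remaining tuples too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{residuethm}]
We work in the $\Q$-vector space of all $\Q$-valued functions on the set of Parshin valuations of $k(X)$. Let $\lambda$ be a linear functional on this space which kills the function $v\mapsto\Res_v\beta$ for every $\beta\in K_d^M(k(X))$. It suffices to show that $\lambda(z)=0$ for every rational cycle $z$.

Let $x$ be a transverse $d$-tuple with sections $s_1,\dots,s_d$, and let $P$ be a closed point. Trivialize $L$ near $P$, so that the $s_i$ become functions $f_i$. Define
$$[x]_P(v)=\det\big(v(f_1),\dots,v(f_d)\big)$$
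if $v$ has center $P$, and $[x]_P(v)=0$ otherwise. Units at $P$ have valuation zero. So $[x]_P$ does not depend on the trivialization, and it vanishes unless $P$ is a zero of $x$. Near a node of $Y$, the section $y_a$ is a local equation for $Y_a$. Hence $z=\sum_Pz_P(a)[a]_P$.

Let $t$ be admissible for $x$, and let $f_0$ be the corresponding function near $P$. For $v$ centered at $P$, multilinearity of the determinant gives
\begin{equation}\label{symbol}
\Res_v\{s_1/t,\dots,s_d/t\}=[x]_P(v)-\sum_i\big[x[i\to t]\big]_P(v).
\end{equation}
Put $\psi_P(x)=\lambda([x]_P)$. Summing \eqref{symbol} over $P$ and applying $\lambda$ proves (B).

Now suppose that $P$ is a zero of $x$ and that $t(P)=0$. Any $d$ of the functions $f_0,\dots,f_d$ form a regular system of parameters at $P$. So $f_0=\sum u_if_i$ with each $u_i$ a unit. If $v$ has center $P$, two of the values $v(f_0),\dots,v(f_d)$ must therefore coincide. Thus the left side of \eqref{symbol} vanishes, which proves (A).

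So $\psi$ is a cocycle, and $\lambda(z)=\langle\psi,z\rangle=0$ by Proposition \ref{pairing}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We take all extensions of $K$ inside a fixed algebraic closure. Recall that $\cH^d(K)$ embeds in $\cT(Kk)$. Let $\alpha\in\cH^d(K)$ be represented on a model $U$. Choose an alteration $X\setminus Y\to\overline U$, and put $E=k(X)$.

By Lemma \ref{edge}, the pullback of $\alpha$ has a $\Q_\ell$-valued cycle on $Y$ as its system of residues. The equations \eqref{cycle} have integer coefficients, so this cycle is a $\Q_\ell$-linear combination of rational cycles. Theorem \ref{residuethm} gives $\beta\in K_d^M(E)\otimes\Q_\ell$ with the same residues. By Corollary \ref{detect}, the class of $\beta$ equals that of $\alpha$ in $\cT(E)$.

Let $K'/K$ be a finite normal extension containing the entries of the symbols in $\beta$, and regard $\beta$ as defined over $K'$. The map $\cH^d(K')\to\cT(K'E)$ is injective, so $c_d(\beta)=\alpha$ in $\cH^d(K')$. By the base change formula for the norm \cite[\S 7.3]{GS}, the restriction of $N_{K'/K}\beta$ to $K'$ is
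$$[K':K]_{\mathrm{insep}}\sum_{\gamma\in\operatorname{Aut}(K'/K)}\gamma\beta.$$
This has class $[K':K]\,\alpha$. Since $\cH^d(K)\to\cH^d(K')$ is injective,
$$\alpha=\frac1{[K':K]}\,c_d\big(N_{K'/K}\beta\big).\qedhere$$
\end{proof}

Let $D_d(K)\subset K_d^M(K)$ be the subgroup of elements having a nonzero integer multiple which is divisible by every power of $\ell$.

\begin{cor}\label{structure}
The subgroup $D_d(K)$ does not depend on $\ell\neq p$, and $c_d$ induces an isomorphism
$$\big(K_d^M(K)/D_d(K)\big)\otimes\Q_\ell\overset{\sim}{\longrightarrow}\cH^d(K).$$
\end{cor}

\begin{proof}
Residues are integers, so an element of $D_d(K)$ has residue zero at every Parshin valuation of $Kk$. Conversely, suppose that all residues of $\beta$ vanish. By Corollary \ref{detect}, its class in $H^d(U,\Z_\ell(d))$ is torsion for some model $U$. So a nonzero multiple of $\beta$ has trivial Galois symbol modulo every power of $\ell$. The norm residue isomorphism $K_d^M(K)/\ell^m\simeq H^d(K,\mu_{\ell^m}^{\otimes d})$ of \cite{Vo} shows that $\beta\in D_d(K)$.

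Thus $D_d(K)$ is the common kernel of the residues. Integer-valued functions which are linearly independent over $\Q$ remain so over $\Q_\ell$. Hence the displayed map is injective. It is surjective by Theorem \ref{main}.
\end{proof}

For a variety $X$ over $\F_q$, let $C_\bullet(X)$ be Kato's complex \cite{Kt} with rational coefficients,
$$C_n(X)=\bigoplus_{\dim\overline{\{x\}}=n}K_n^M(\kappa(x))\otimes\Q.$$
Its differentials are given by tame symbols and norms. Let $D_n(X)\subset C_n(X)$ be the sum of the spaces $D_n(\kappa(x))\otimes\Q$, with $D_0(X)=0$.

\begin{cor}\label{gersten}
Let $X$ be smooth and projective over $\F_q$. Then $D_\bullet(X)$ is a subcomplex, and $C_\bullet(X)/D_\bullet(X)$ is exact in positive degrees. In particular, $CH_0(X,2)\otimes\Q$ is spanned by the images of the groups $CH_0(S,2)$, where $S$ runs over the smooth projective surfaces mapping to $X$.
\end{cor}

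\begin{proof}
For a separated $\F_q$-scheme $T$ of finite type, let $h_i(T)$ be the generalized eigenspace of Frobenius for the eigenvalue $1$ on $H_c^i(\overline T,\Q_\ell)^\vee$. These groups have localization sequences. If $U$ is smooth and affine of dimension $n$, then
$$H^i_c(\overline U,\Q_\ell)^\vee=H^{2n-i}(\overline U,\Q_\ell(n)).$$
This vanishes for $i<n$, and it has negative weights for $i>n$. The proof of Lemma \ref{edge}, applied to an alteration, shows that Frobenius acts semisimply on $\varinjlim_U h_n(U)$. So this limit is $\cH^n(\F_q(U))$.

The niveau spectral sequence \cite{BO} therefore shows that $h_\bullet(X)$ is the homology of a complex with terms $\bigoplus_x\cH^n(\kappa(x))$. With finite coefficients, its differentials are given up to sign by residues and corestrictions \cite{JSS}. They are thus compatible with tame symbols and norms. The same holds with $\Q_\ell$-coefficients, because Corollary \ref{detect} detects classes by finite coefficients. By Corollary \ref{structure}, $D_\bullet(X)$ is a subcomplex and our complex is $(C_\bullet(X)/D_\bullet(X))\otimes\Q_\ell$. Purity gives $h_n(X)=0$ for $n>0$.

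For a field, $CH^n(-,n)$ is $K_n^M$ \cite{To}, and $CH^n(-,m)$ vanishes if $m<n$, or if $n\leq1$ and $m>n$. Hence the niveau spectral sequence for higher Chow groups gives $CH_0(X,2)\otimes\Q=H_2(C_\bullet(X))$. By exactness, each class is represented by an element of $D_2(X)$. Let $S\to X$ be a projective resolution of the closure of a two-dimensional point $x$. An element of $D_2(\kappa(x))$ has tame symbols on $S$ with trivial divisor, so these are roots of unity. It therefore defines a class in $CH_0(S,2)\otimes\Q$.
\end{proof}

\begin{rem}
Parshin's conjecture predicts that $D_d(K)$ is torsion, so that $c_d$ is also injective. We do not prove this. Nor do we prove Conjecture \ref{conj} for $1<n<d$. In that range, $n$ general hyperplanes cut out an irreducible variety rather than a finite set, and Proposition \ref{key} has no evident counterpart.
\end{rem}

\end{document}
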